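\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Simple groups with the same integral group ring]{Infinitely many
finitely presented simple groups with the same integral group ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer the isomorphism problem for integral group rings in the
negative for simple groups. We construct infinitely many pairwise
non-isomorphic infinite simple groups, all finitely presented and
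indeed of type $F_\infty$, whose integral group rings are isomorphic.
Their full and reduced $C^*$-algebras and their von Neumann algebras
are isomorphic as well. The groups are relatives of Thompson's group
$V$, and the isomorphisms come from twisting the subdivision rule of
a Cantor set by a unit in the group ring of a finite symmetric group.
The same method gives continuum many countable locally finite simple
groups with a common integral group ring.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

The isomorphism problem for group rings, which goes back to Higman's
thesis \cite{Hig40}, asks for which groups one has
\[ \Z G\cong \Z G'\quad\Longrightarrow\quad G\cong G'.\]
Much is known when $G$ is finite; see \cite{MdR} for a survey. The
implication holds for finite nilpotent groups \cite{RS} and for
finite simple groups \cite{KLST}, and a finite simple group is even
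determined by its complex group algebra \cite{TV}. In general it
fails. Mazur \cite{Maz} observed that an outer automorphism of a
finite group which is induced by a unit of the group ring leads to
counterexamples among finite-by-cyclic groups. Roggenkamp and
Zimmermann \cite{RZ} carried this out over a suitable coefficient
ring, and Hertweck \cite{Her} found two non-isomorphic finite
solvable groups with the same integral group ring. These
constructions rest on a finite normal subgroup. To our knowledge the
problem has remained open for infinite simple groups, and no infinite
family of finitely generated groups of any kind was known to share an
integral group ring.

In this paper we settle both points. Our main result,
Theorem~\ref{main}, provides pairwise non-isomorphic infinite simple
groups $G_0,G_1,G_2,\ldots$ with
\[ \Z G_0\cong\Z G_1\cong\Z G_2\cong\cdots.\]
They are of type $F_\infty$, meaning that each has a classifying
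space with finitely many cells in every dimension, so in particular
they are finitely presented. The first is one of the
R\"over--Nekrashevych groups $V_d(H)$, with $H$ finite, studied in
\cite{Nek,FH,BDJ}. The size of the family cannot be improved, since
at most countably many groups can share the integral group ring of a
finitely generated group. Without finite generation we obtain in
Theorem~\ref{locfin} continuum many countable simple groups with the
same integral group ring, each an increasing union of finite groups.

The idea is as follows. An element of a group such as $V_d(H)$ is
given by a finite table, and tables are identified according to a
subdivision rule, which depends on an action of $H$ on $d$ letters.
Conjugating this action by a permutation of the letters does not
change the group. We show in Section~3 that conjugating it by a
\emph{unit of the group ring} of the symmetric group does not change
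the group ring. The rule plays here the part of the coproduct in
Drinfeld's twisting \cite{Dri}. Our formula for the isomorphism is an
analogue of Cuntz's formula for the endomorphisms of $\mathcal O_d$
\cite{Cun}, and is in the spirit of Jones's construction of
representations of Thompson groups from functors on forests
\cite{Jon}. Absorbing a unit into a generator of infinite order is
also the principle behind \cite{Maz}. The twist has a unitary version,
which gives the statements about operator algebras (Section~3.1), and
over $\Q$ it already applies to two Klein four-groups on six letters
(Section~3.2).

Meanwhile, conjugation by a unit can change the number of letters
fixed by the whole of $H$, and the group remembers this number. We
explain this in Section~2 by means of Rubin's reconstruction theorem.
Section~4 supplies suitable units with integer coefficients, for
$H=\Z/6\times\Z/6$. One alphabet carries only finitely many actions,
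so in Section~5 we first describe a single group by larger and larger
graphs, and then twist each description. The locally finite case is
in Section~6.

\subsection{Groups of tables}

By a \emph{graph} $E$ we mean a countable directed graph, with a
finite non-empty set of vertices called roots, in which every vertex
can be reached from a root and every vertex $v$ emits a finite set
$E_v$ of at least two edges. We write $E_{vw}$ for the set of edges
from $v$ to $w$ and put
\[ \Gamma_v=\prod_w \Sym(E_{vw}).\]
Let $\Omega_v$ be the Cantor set of infinite paths starting at $v$,
and $\Omega$ the disjoint union of the $\Omega_v$ over the roots. The
letters $p,q,r$ denote finite paths starting at a root, length zero
being allowed. The \emph{type} $t(p)$ is the last vertex of $p$, and
its \emph{cylinder} is $C_p=p\,\Omega_{t(p)}\subset\Omega$. Two
cylinders are nested or disjoint, and $C_p$ determines $p$.

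Let $H\ne1$ be a finite group. An \emph{action} $\sigma$ of $H$ on
$E$ is a family of homomorphisms $\sigma_v:H\to\Gamma_v$. It makes
$H$ act on paths edge by edge, and we always require this action to
be faithful on every $\Omega_v$. An \emph{elementary map} is one of
the form
\[ C_p\to C_q,\qquad px\mapsto q\,\sigma(h)x,
\qquad t(p)=t(q),\quad h\in H.\]
It determines $p$, $q$ and its \emph{label} $h$. We let
$G=G(E,\sigma)$ be the countable group of all homeomorphisms of
$\Omega$ which are locally elementary. For clopen $U\subset\Omega$ we
write $G_U$ for the subgroup acting trivially outside $U$, and we let
$h^{(p)}\in G_{C_p}$ be the element $px\mapsto p\,\sigma(h)x$.

A \emph{partition} is a finite set $P$ of paths whose cylinders
partition $\Omega$. Its \emph{expansion} at $p\in P$ replaces $p$ by
the paths $pe$, $e\in E_{t(p)}$. Every partition comes from the set
of roots by repeated expansion, and can in turn be expanded to the
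set of all paths of any sufficiently large length. A \emph{table}
$w:P\to Q$ is a type-preserving bijection between partitions together
with a label in $H$ for each $p\in P$. The corresponding elementary
maps make up an element $[w]\in G$, and every element arises in this
way. Tables are composed by composing the bijections and multiplying
the labels, an operation which does not involve $\sigma$.

The action enters through the subdivision rule. If $w$ sends $p$ to
$q$ with label $h$, and $v=t(p)$, the \emph{expansion} of $w$ at $p$
replaces this entry by
\begin{equation}\label{rule}
pe\mapsto q\,\sigma_v(h)e\quad\hbox{with label }h,\qquad e\in E_v.
\end{equation}
This leaves $[w]$ unchanged. An element of $G$ has at most one table
with a given domain, so any two of its tables become equal after
repeated expansion.

Two kinds of graph will be needed. We call $E$ \emph{full} if it has
finitely many vertices and every $E_{vw}$ is non-empty. We call it a
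\emph{chain} if its vertices are $0,1,2,\ldots$, its only root is
$0$, and all edges from $n$ end at $n+1$. A graph with one vertex and
$d$ edges is full and gives the group $V_d(H)$. In that case the
tables with trivial labels give the Higman--Thompson group $V_d$.

\section{Simplicity and the Fixed-Point Invariant}

We begin with the groups themselves. The first three results are of a
familiar kind, see \cite{Nek,FH,Mat}, and we include the short
arguments in the form that we need.

\begin{lemma}\label{move}
Let $E$ be full, let $U\subsetneq W$ be clopen subsets of $\Omega$,
and let $U'\subset W$ be open and non-empty. Then $gU\subset U'$ for
some $g\in G_W$.
\end{lemma}
\begin{proof}
Since $E$ is full, $U'$ contains any finite number of disjoint
cylinders of prescribed types. If $U\cap U'=\emptyset$, we write $U$
as a disjoint union of cylinders and exchange these with cylinders of
the same types in $U'$. In general, choose a cylinder $C\subset U'$
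missing some point of $W\setminus U$. By the first case we can move
$U$ into the non-empty clopen set $W\setminus(U\cup C)$, and then
move that set into $C$.
\end{proof}

\begin{prop}\label{simple}
If $E$ is full then every proper quotient of $G(E,\sigma)$ is
abelian. In particular, if $G(E,\sigma)$ is perfect then it is
simple.
\end{prop}
\begin{proof}
Let $N$ be a normal subgroup containing $n\ne1$, and write $\bar G_U$
for the image of $G_U$ in $G/N$. Choose a cylinder $C$ disjoint from
$nC$. For $a,b\in G_C$ the elements $nan^{-1}$ and $b$ commute, so
$\bar G_C$ is abelian. By Lemma~\ref{move}, $\bar G_U$ is abelian for
every clopen $U\ne\Omega$.

Given clopen sets $\emptyset\ne U'\subset U\ne\Omega$, choose a clopen
$W$ with $U\subsetneq W\subsetneq\Omega$. The lemma conjugates $G_U$
into $G_{U'}$ by an element of $G_W$, and $\bar G_W$ is abelian, so
$\bar G_U=\bar G_{U'}$. Any two non-empty clopen sets contain
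cylinders whose union is not $\Omega$. Hence $\bar G_U$ is the same
abelian group for all non-empty clopen $U\ne\Omega$.

It remains to see that these $G_U$ generate $G$. Given $g\ne1$,
choose a cylinder $C$ with $C\cap gC=\emptyset$ and
$C\cup gC\ne\Omega$. Let $s\in G_{C\cup gC}$ act as $g$ on $C$ and as
$g^{-1}$ on $gC$. Then $sg\in G_{\Omega\setminus C}$.
\end{proof}

\begin{corollary}\label{VdH}
If $d$ is even and $d-1$ is prime to $|H|$, then $V_d(H)$ is an
infinite simple group of type $F_\infty$.
\end{corollary}
\begin{proof}
For every finite $H$ the group $V_d(H)$ is of type $F_\infty$ by
\cite[Theorem~1.1]{FH}. It is generated by $V_d$, which is infinite
and simple for even $d$ \cite{Hig74}, and the $h^{(p)}$ with $p$ of
positive length. For fixed $h$ these are all conjugate. Indeed,
disjoint cylinders can be exchanged, while two nested proper
cylinders are both disjoint from a third. By (\ref{rule}), $h^{(p)}$
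is the product of an element of $V_d$ and the $d$ elements
$h^{(pe)}$. Its image in the abelianisation is therefore killed by
$d-1$ as well as by $|H|$. So $V_d(H)$ is perfect and
Proposition~\ref{simple} applies.
\end{proof}

To tell our groups apart we use the theorem of Rubin \cite{Rub}, as
was done for the $V_d(H)$ in \cite{FH,BDJ}. A group $G$ of
homeomorphisms of a Cantor set is \emph{locally dense} if, for every
clopen $U$ and $x\in U$, the closure of the orbit $G_Ux$ has
non-empty interior. The theorem says that every isomorphism between
two such groups is conjugation by a homeomorphism. If $E$ is full or
a chain then all orbits of $G_{C_p}$ in $C_p$ are dense. In the first
case this follows from Lemma~\ref{move}, and in the second we may
permute at will the cylinders of any given length. So Rubin's theorem
applies.

For a finite subgroup $K\subset G$, let $Y_K$ be the set of points
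fixed by $K$ at which the group of germs of $K$ has order $|H|$. Let
$M(G)$ be the additive group of functions $\Omega\to\Z$ generated by
the characteristic functions $1_{Y_K}$. It is a $G$-module, and we
write $M(G)_G$ for its coinvariants. By Rubin's theorem, for a fixed
$H$, the groups $M(G)$ and $M(G)_G$ depend only on the isomorphism
class of $G$. We compute them in terms of
\[ \K(E,\sigma)=\Big(\bigoplus_v\Z\eps_v\Big)\Big/
\Big\langle\eps_v-\sum_w|E_{vw}^H|\,\eps_w\Big\rangle,\]
where $E^H_{vw}$ is the set of edges from $v$ to $w$ fixed by all of
$H$. This is the Bowen--Franks group of the graph of fixed edges. Its
role for the full groups of shifts of finite type is explained in
\cite{Mat}.

\begin{prop}\label{invariant}
Let $E$ be full or a chain, and $G=G(E,\sigma)$. If $H$ fixes no edge
then $M(G)=0$. If every vertex emits an edge fixed by $H$ then
$M(G)\ne0$ and $M(G)_G\cong\K(E,\sigma)$.
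\end{prop}
\begin{proof}
Let $Z_p$ consist of the points $px$ such that every edge of $x$ is
fixed by $H$. We claim that the $1_{Z_p}$ generate $M(G)$. First,
$Z_p=Y_K$ for $K=\{h^{(p)}:h\in H\}$. Conversely, given a finite $K$,
take a partition on whose cylinders all elements of $K$ are
elementary, and let $C_p$ be one of these cylinders which meets
$Y_K$. For $k\in K$ the cylinders $C_p$ and $kC_p$ meet, so they are
nested, and they are equal because $k$ has finite order. The labels
therefore define a homomorphism $K\to H$. By faithfulness its image
is the group of germs of $K$ at any point of $C_p$ fixed by $K$.
Hence it is onto and $Y_K\cap C_p=Z_p$, which proves the claim.

If no edge is fixed then every $Z_p$ is empty. Suppose instead that
every vertex emits a fixed edge, so that no $Z_p$ is empty. We have
\begin{equation}\label{cells}
1_{Z_p}=\sum_{e\in E_{t(p)}^H}1_{Z_{pe}}.
\end{equation}
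These are defining relations for $M(G)$. Indeed, they allow us to
rewrite any linear combination in terms of paths of one length, and
the sets $Z_p$ for such paths are disjoint. So
$1_{Z_p}\mapsto\eps_{t(p)}$ defines a homomorphism
$M(G)\to\K(E,\sigma)$. It factors through $M(G)_G$, since an
elementary map $C_p\to C_q$ carries $Z_p$ onto $Z_q$.

To obtain an inverse it suffices, by (\ref{cells}), to show that the
class of $1_{Z_p}$ in $M(G)_G$ depends only on $t(p)$. Let
$t(p)=t(q)$ with $p\ne q$. Applying (\ref{cells}) once, we may assume
that both paths have positive length. If $C_p$ and $C_q$ are
disjoint, as they always are in a chain, then an element of $G$
exchanges $Z_p$ and $Z_q$. Otherwise $E$ is full and both cylinders
are disjoint from a third of the same type.
\end{proof}

\section{Twisting by Units}

We now consider two actions $\sigma,\sigma'$ of $H$ on the same graph
$E$, with groups $G$ and $G'$. A table $w$ defines both $[w]\in G$
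and $[w]'\in G'$. The assignment $[w]\mapsto[w]'$ respects
composition of tables but not their expansion, so it is in general
not well defined. We correct it by inserting a factor on each side.

Let $R$ be a commutative ring. For $\pi\in\Gamma_{t(p)}$, let $\pi_p$
be the homeomorphism which sends $pex$ to $p\,\pi(e)x$ and is trivial
outside $C_p$. It has a table with trivial labels, so it lies in both
$G$ and $G'$. Extending linearly, we obtain unital algebra maps
$a\mapsto a_p$ from $R\Gamma_{t(p)}$ to $RG$ and to $RG'$. Elements
$a_p$ and $b_q$ commute when $C_p$ and $C_q$ are disjoint.

Given a unit $u_v\in R\Gamma_v$ for each vertex, we abbreviate
$(u_{t(p)})_p$ to $u_p$, and for a partition $P$ we put
\[ F_P=\prod_r u_r.\]
Here $r$ runs over the set of proper prefixes of members of $P$, and
longer paths stand to the left of shorter ones. For the partition by
roots, $F_P=1$. If $p\in P$, then every such $r$ which is at least as
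long as $p$ has $C_r\cap C_p=\emptyset$. Hence the expansion
$\tilde P$ of $P$ at $p$ satisfies
\begin{equation}\label{F}
F_{\tilde P}=u_pF_P.
\end{equation}

\begin{thm}\label{twist}
Suppose that the units $u_v\in R\Gamma_v$ satisfy
\begin{equation}\label{inter}
\sigma_v(h)\,u_v=u_v\,\sigma'_v(h)
\end{equation}
for all vertices $v$ and all $h\in H$. Then there is an isomorphism
of $R$-algebras $\Phi:RG\to RG'$ given on tables $w:P\to Q$ by
\[ \Phi([w])=F_Q^{-1}\,[w]'\,F_P.\]
\end{thm}
\begin{proof}
Let $w$ send $p$ to $q$ with label $h$, and let $\tilde w$ be its
expansion at $p$ with respect to $\sigma$. Put $v=t(p)$,
$\alpha=\sigma_v(h)$ and $\beta=\sigma'_v(h)$. Then
\[ [w]'(pex)=q\,\beta(e)\,\sigma'(h)x,\qquad
[\tilde w]'(pex)=q\,\alpha(e)\,\sigma'(h)x,\]
and the two maps agree outside $C_p$. Consequently
\[ [\tilde w]'=(\alpha\beta^{-1})_q[w]',\qquad
[w]'a_p=(\beta a\beta^{-1})_q[w]',\]
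where the second identity holds for $a\in\Gamma_v$ and hence for
$a\in R\Gamma_v$. Using (\ref{inter}) we find
\[ u_q^{-1}[\tilde w]'u_p
=(u_v^{-1}\alpha\,u_v\beta^{-1})_q[w]'=[w]'.\]
By (\ref{F}), the formula for $\Phi$ gives the same value on $w$ and
on $\tilde w$. Thus $\Phi$ is well defined on $G$. After expansion,
any two elements of $G$ have composable tables $w_1:P\to Q$ and
$w_2:Q\to Q'$. The factors $F_Q^{\pm1}$ cancel in
$\Phi([w_2])\Phi([w_1])$, leaving $\Phi([w_2w_1])$. So $\Phi$ extends
to an algebra map.

The units $u_v^{-1}$ satisfy (\ref{inter}) with $\sigma$ and
$\sigma'$ exchanged. Let $\bar F_P$ be the products formed from them,
so that $\bar F_{\tilde P}=u_p^{-1}\bar F_P$, and let
\[ \Psi:RG'\to RG,\qquad \Psi([w]')=\bar F_Q^{-1}[w]\bar F_P\]
be the resulting algebra map. We claim that
$\Psi(F_P)=\bar F_P^{-1}$. This holds for the partition by roots.
Assume it for $P$, and let $\tilde P$ be the expansion at $p$. Each
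$\pi_p$ has a table $\tilde P\to\tilde P$ with trivial labels, so by
linearity
\[ \Psi(u_p)=\bar F_{\tilde P}^{-1}u_p\bar F_{\tilde P}
=\bar F_P^{-1}u_p\bar F_P.\]
Therefore
$\Psi(F_{\tilde P})=\Psi(u_p)\Psi(F_P)=\bar F_P^{-1}u_p
=\bar F_{\tilde P}^{-1}$, and the claim follows by induction. Now
\[ \Psi\Phi([w])=\bar F_Q\,\big(\bar F_Q^{-1}[w]\bar F_P\big)\,
\bar F_P^{-1}=[w],\]
and $\Phi\Psi=\id$ by symmetry.
\end{proof}

\subsection{The unitary version}

For $R=\C$ we regard $\C G$ as a $*$-algebra with $g^*=g^{-1}$, and
write $\tau$ for the canonical trace, which takes the coefficient of
the identity. The twist can be chosen to preserve both structures.
The argument for the trace is of the kind used for characters of
Higman--Thompson groups in \cite{DM}.

\begin{prop}\label{unitary}
Let $E$ be full or a chain, and suppose that \textup{(\ref{inter})}
holds for some units $u_v\in\C\Gamma_v$. Then there is a
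trace-preserving $*$-isomorphism $\C G\to\C G'$. It extends to
isomorphisms of the full and reduced $C^*$-algebras and of the von
Neumann algebras,
\[ C^*(G)\cong C^*(G'),\qquad C^*_r(G)\cong C^*_r(G'),\qquad
L(G)\cong L(G').\]
\end{prop}
\begin{proof}
By (\ref{inter}) and its adjoint, $u_v^*u_v$ commutes with
$\sigma'_v(H)$. Replacing $u_v$ by $u_v(u_v^*u_v)^{-1/2}$ in the
finite-dimensional $C^*$-algebra $\C\Gamma_v$, we may assume that
$u_v$ is unitary. Then each $\Phi(g)$ is unitary, so $\Phi$ is a
$*$-isomorphism.

Let $\chi=\tau\circ\Phi$, a trace on $\C G$. If $[w]\ne1$ for a table
$w:P\to P$ with equal domain and range, then $[w]'\ne1$ and
\[ \chi([w])=\tau(F_P^{-1}[w]'F_P)=0.\]
Now let $g\ne1$ be arbitrary. It restricts to an elementary map
$C_p\to C_q$ between some pair of disjoint cylinders. Choose
involutions $s_1,s_2,\ldots$ with disjoint supports, each exchanging
two cylinders in $C_q$ by elementary maps, and put $g_i=s_igs_i$. For
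$i\ne j$ the element
\[ g_i^{-1}g_j=s_i\,(g^{-1}s_is_jg)\,s_j\]
exchanges eight disjoint cylinders in pairs by elementary maps, four
in $C_p$ and four in $C_q$, and is trivial elsewhere. It therefore
has a table of the kind just considered, so $\chi(g_i^{-1}g_j)=0$.
The vectors $\Phi(g_i)\in\ell^2(G')$ are thus orthonormal, and they
all have the same coefficient $\chi(g_i)=\chi(g)$ at the identity.
Bessel's inequality gives $\chi(g)=0$.

So $\Phi$ preserves the trace. The three completions are determined
by the $*$-algebra together with its trace.
\end{proof}

\subsection{Two Klein four-groups on six letters}

Away from the primes dividing the order of the acting group, the
units required by (\ref{inter}) are supplied by character theory. We
write $\Z_\ell$ for the $\ell$-adic integers.

\begin{lemma}\label{local}
Let $\sigma,\sigma':K\to\Gamma=\Sym(n)$ be actions of a finite group
with the same permutation character. Let $R=\Q$, or $R=\Z_\ell$ for a
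prime $\ell$ not dividing $|K|$. Then there is a unit $u\in R\Gamma$
with $\sigma(k)u=u\sigma'(k)$ for all $k\in K$.
\end{lemma}
\begin{proof}
The cycle type of a permutation is determined by the numbers of fixed
points of its powers, so $\sigma(k)$ and $\sigma'(k)$ are conjugate
for each $k$. Let $K\times\Gamma$ act on $R\Gamma$ by
$x\mapsto\sigma(k)x\gamma^{-1}$, and likewise for $\sigma'$. These
two permutation modules have the same character. Their point
stabilisers have order $|K|$, which is invertible in $R$, so both are
projective. Over $\Q$ and over $\Z_\ell$, finitely generated
projective modules for a finite group are determined by their
characters \cite[\S\S12.1, 16.1]{Ser}. So there is an isomorphism
from the second module to the first. It commutes with right
multiplication by $\Gamma$, hence is left multiplication by a unit
$u$, and its $K$-equivariance is the stated relation.
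\end{proof}

As a first example we take the two subgroups
\[ K=\langle(12)(34),(13)(24)\rangle,\qquad
K'=\langle(12)(34),(12)(56)\rangle\]
of $\Sym(6)$.

\begin{corollary}
The groups $V_6(K)$ and $V_6(K')$ are non-isomorphic infinite simple
groups of type $F_\infty$. They have isomorphic rational group
algebras, isomorphic full and reduced $C^*$-algebras and isomorphic
von Neumann algebras.
\end{corollary}
\begin{proof}
Both are simple and of type $F_\infty$ by Corollary~\ref{VdH}. We
regard $K$ and $K'$ as two actions of $\Z/2\times\Z/2$. In each of
them every non-identity element fixes two letters, so
Lemma~\ref{local}, Theorem~\ref{twist} and Proposition~\ref{unitary}
apply. However, $K$ fixes the letters $5$ and $6$, while no letter is
fixed by all of $K'$. By Proposition~\ref{invariant} the groups are
not isomorphic.
\end{proof}

\section{Units with Integer Coefficients}

Let $X,X'$ be finite $H$-sets of the same size. By an
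\emph{$R$-equivalence} $X'\to X$ we mean a formal $R$-linear
combination of bijections $X'\to X$ which commutes with $H$ and has a
two-sided inverse of the same kind. Once the underlying sets are
identified, this is just a unit of $R\,\Sym(X)$ satisfying
(\ref{inter}). It gives in particular an isomorphism of permutation
modules. Non-isomorphic transitive actions with isomorphic
permutation modules over $\Z$ were found by Scott \cite{Sco}. We need
the stronger relation just defined, but we have no need of
transitivity.

We write $X+Y$ for the disjoint union of $H$-sets and $kX$ for the
disjoint union of $k$ copies of $X$. Disjoint union of bijections
extends bilinearly to an operation $\otimes$ on their linear
combinations. Equivalences $f:X'\to X$ and $g:Y'\to Y$ then give an
equivalence $f\otimes g:X'+Y'\to X+Y$.

We recall two standard facts about a $\Z$-order $\Lambda$ in a
finite-dimensional semisimple $\Q$-algebra $\Q\Lambda$. An
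\emph{id\`ele} is a family $\alpha=(\alpha_\ell)$ of units of the
algebras $\Q_\ell\otimes\Lambda$, with $\alpha_\ell$ a unit of
$\Lambda_\ell=\Z_\ell\otimes\Lambda$ for almost all primes $\ell$. It
defines the locally free right module $\alpha\Lambda$ with
completions $\alpha_\ell\Lambda_\ell$. First, taking the stable
isomorphism class of $\alpha\Lambda$ is a homomorphism from the
id\`eles to a finite abelian group $\Cl(\Lambda)$
\cite[\S49]{CR}. Second, if no simple factor of $\Q\Lambda$ is a
totally definite quaternion algebra, then Jacobinski's cancellation
theorem \cite{Jac}, \cite[\S51]{CR} says that $\alpha\Lambda$ is free
whenever its class is zero. In that case the kernel of the
homomorphism is exactly
\begin{equation}\label{kernel}
(\Q\Lambda)^\times\cdot\prod_\ell\Lambda_\ell^\times.
\end{equation}

\begin{prop}\label{global}
Let $H$ be abelian, and let $X,X'$ be equivalent over $\Q$ and over
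$\Z_\ell$ for every prime $\ell$. Then $kX$ and $kX'$ are
$\Z$-equivalent for some $k\ge1$.
\end{prop}
\begin{proof}
Let $\Lambda^{(k)}$ be the centraliser of $H$ in $\Z\,\Sym(kX)$. The
orbit sums for the conjugation action of $H$ form a basis of it, so
its formation commutes with extension of scalars. The rational group
algebra of a symmetric group is the product of the algebras
$\mathrm{End}_\Q(W)$ over its simple modules $W$. Hence
$\Q\Lambda^{(k)}$ is the product of the $\mathrm{End}_{\Q H}(W)$. As
$H$ is abelian, this is a product of matrix algebras over cyclotomic
fields, and (\ref{kernel}) applies.

Let $f:X'\to X$ be a $\Q$-equivalence. It is a $\Z_\ell$-equivalence
for almost all $\ell$. For these primes put $f_\ell=f$, and for the
others let $f_\ell$ be any $\Z_\ell$-equivalence. Then
$\alpha=(ff_\ell^{-1})$ is an id\`ele of $\Lambda^{(1)}$. Let $k$ be
the order of $\Cl(\Lambda^{(1)})$, so that $\alpha^k$ belongs to the
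set (\ref{kernel}) for $\Lambda^{(1)}$.

Let $\iota_i:\Lambda^{(1)}\to\Lambda^{(k)}$ be the ring homomorphism
given by permuting the $i$th copy of $X$. Then $\iota_1(\alpha^k)$
belongs to the set (\ref{kernel}) for $\Lambda^{(k)}$. The $\iota_i$
are conjugate to one another by permutations of the copies, and these
are units of $\Lambda^{(k)}$. Since $\Cl(\Lambda^{(k)})$ is abelian,
the id\`ele
\[ \alpha^{\otimes k}=\iota_1(\alpha)\cdots\iota_k(\alpha)\]
has the same class as $\iota_1(\alpha^k)$, namely zero. Thus
$\alpha_\ell^{\otimes k}=y\gamma_\ell$ for all $\ell$, where $y$ is a
unit of $\Q\Lambda^{(k)}$ and $\gamma_\ell$ is a unit of
$\Lambda^{(k)}_\ell$. The $\Q$-equivalence
\[ y^{-1}f^{\otimes k}=\gamma_\ell\,f_\ell^{\otimes k}:kX'\to kX\]
is then a $\Z_\ell$-equivalence for every $\ell$. So both it and its
inverse have integer coefficients.
\end{proof}

We satisfy the local hypotheses by combining the example of
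Section~3.2 with its analogue at the prime $3$. For the rest of the
paper we fix
\[ H=H_2\times H_3,\qquad H_n=\Z/n\times\Z/n.\]
For $n=2,3$, let $A_n$ be the regular $H_n$-set together with $n$
fixed points. Let $B_n$ be the disjoint union of the $H_n/L$, where
$L$ runs over the $n+1$ subgroups of order $n$. Each of these sets
has $n^2+n$ points, and in each of them a non-identity element fixes
exactly $n$ points. We define $H$-sets
\[ X=(A_2\times A_3)+(B_2\times B_3),\qquad
X'=(B_2\times A_3)+(A_2\times B_3).\]
Both are faithful and have $144$ points. The group $H$ fixes six
points of $X$ and no point of $X'$. Since all the $A_n$ and $B_n$
have even size, $H$ acts on each of the four products by even
permutations.

\begin{corollary}\label{ST}
There is an integer $k\ge1$ such that $S=kX$ and $T=kX'$ are
$\Z$-equivalent.
\end{corollary}
\begin{proof}
Let $R=\Q$, or $R=\Z_\ell$ with $\ell\ne2$. By Lemma~\ref{local} the
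$H_2$-sets $A_2$ and $B_2$ are $R$-equivalent. Apply to such an
equivalence the linear extension of $\pi\mapsto\pi\times\id$. The
result is invertible and commutes with both $H_2$ and $H_3$. So
$B_2\times A_3$ is equivalent to $A_2\times A_3$, and $A_2\times B_3$
to $B_2\times B_3$. For $R=\Z_2$ we use instead the equivalence of
the $H_3$-sets $A_3$ and $B_3$. This makes $B_2\times A_3$ equivalent
to $B_2\times B_3$, and $A_2\times B_3$ to $A_2\times A_3$. In every
case $X'$ is $R$-equivalent to $X$, and Proposition~\ref{global}
applies.
\end{proof}

We fix such $k$, $S$ and $T$, and put $m=6k$. Thus
\[ |S|=|T|=144k,\qquad |S^H|=m,\qquad |T^H|=0.\]

\section{The Finitely Presented Simple Groups}

For finite $H$-sets $A$ and $B$, with $A$ faithful and $B$ non-empty,
consider the full graph with two vertices $1,2$, both of them roots,
in which $E_{11}=A$ and $E_{12}=B$, while $E_{21}$ and $E_{22}$ each
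consist of two edges fixed by $H$. We write $G(A,B)$ for its group.
The following changes of graph are equivariant forms of standard
moves in symbolic dynamics, compare \cite{Fra}.

\begin{lemma}\label{moves}
\textup{(i)} $G(A,A)\cong V_d(H)$, where $d=|A|+2$ and the alphabet
is $A$ together with two fixed letters.

\textup{(ii)} $G(A,B+Y)\cong G(A+2Y,B+2Y)$ for every finite $H$-set
$Y$.
\end{lemma}
\begin{proof}
(i) Let $D_1=A$, let $D_2$ consist of two fixed letters, and put
$D=D_1+D_2$. Both $E_{v1}$ and $E_{v2}$ are copies of $D_v$, so every
edge carries a letter, and this letter determines its initial vertex.
Reading letters is therefore an $H$-equivariant homeomorphism
$\Omega\to D^\N$. A finite path $p$ amounts to an arbitrary word
$\bar p$ together with a type $v$. The elementary maps of $G(A,A)$
thus become the maps $\bar px\mapsto\bar q\,\sigma(h)x$, for
arbitrary words $\bar p,\bar q$, restricted to those $x$ whose first
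letter lies in a given $D_v$. So the two notions of locally
elementary homeomorphism agree.

(ii) Replace each edge $y\in Y\subset E_{12}$ by four new edges, one
for each two-step path $ye$ with $e\in E_2$. Since $H$ fixes $E_2$
pointwise, the new edges form two copies of $Y$ ending at $1$ and two
copies ending at $2$. The result is the graph of $G(A+2Y,B+2Y)$.
Every infinite path in the old graph splits uniquely into edges of
the new one, and this identifies the spaces $\Omega_v$ of the two
graphs $H$-equivariantly. The new finite paths are exactly the old
ones which do not end with an edge of $Y$, and types are preserved.
So new elementary maps are old elementary maps. Conversely, an old
elementary map $C_p\to C_q$ is a new one if $t(p)=1$, and it
restricts to a new one on each $C_{pe}$ if $t(p)=2$.
\end{proof}

We need not check perfectness and finiteness properties for each of
our groups separately, because the group ring determines them.

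\begin{lemma}\label{transfer}
Let $G,G'$ be any groups with $\Z G\cong\Z G'$. If $G$ is perfect and
of type $F_\infty$, then so is $G'$.
\end{lemma}
\begin{proof}
A group is perfect if and only if it has no non-trivial homomorphism
to $\C^\times$, that is, if and only if the augmentation is the only
ring homomorphism from its integral group ring to $\C$. So $G'$ is
perfect and the isomorphism preserves augmentations. The trivial
$\Z G'$-module therefore has a resolution by finitely generated free
modules. By \cite[VIII.7]{Bro} it remains to show that $G'$ is
finitely presented.

The ring $\Z G'\cong\Z G$ is finitely presented. The supports of a
finite set of ring generators generate $G'$, so $G'=L/N$ with $L$
free of finite rank. As $\Z L$ is a finitely generated ring, the
kernel of $\Z L\to\Z G'$ is finitely generated as a two-sided ideal.
It is therefore generated by finitely many elements $n_i-1$ with
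$n_i\in N$, and then $N$ is the normal closure of the $n_i$.
\end{proof}

With $S$ and $T$ as in Section~4, we now define
\[ G_j=G\big(S+(2j+1)T,\ (j+1)S+T\big),\qquad j=0,1,2,\ldots.\]

\begin{thm}\label{main}
The $G_j$ are pairwise non-isomorphic infinite simple groups of type
$F_\infty$, and $\Z G_j\cong\Z G_0$ for all $j$. Moreover there are
trace-preserving $*$-isomorphisms $\C G_j\cong\C G_0$, so the $G_j$
also have isomorphic full $C^*$-algebras, reduced $C^*$-algebras and
von Neumann algebras.
\end{thm}
\begin{proof}
By Lemma~\ref{moves}(i), $G_0=G(S+T,S+T)$ is isomorphic to $V_d(H)$
with $d=288k+2$. Here $d$ is even and $d-1$ is prime to $6$, so $G_0$
is simple and of type $F_\infty$ by Corollary~\ref{VdH}.

Applying Lemma~\ref{moves}(ii) $j$ times with $Y=S$ gives
\[ G_0\cong G\big((2j+1)S+T,\ (j+1)S+T\big).\]
The group on the right and the group $G_j$ come from two actions of
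$H$ on one graph. These differ only on $E_{11}$, where $2j$ copies of
$S$ are replaced by $2j$ copies of $T$. By Corollary~\ref{ST} there
is a unit $u_1\in\Z\,\Sym(E_{11})\subset\Z\Gamma_1$ satisfying
(\ref{inter}), and we take $u_2=1$. Theorem~\ref{twist} gives
$\Z G_0\cong\Z G_j$, and Proposition~\ref{unitary} gives the
assertions over $\C$. By Lemma~\ref{transfer} the group $G_j$ is
perfect and of type $F_\infty$. It is infinite, and it is simple by
Proposition~\ref{simple}.

Finally, in the graph of $G_j$ both vertices emit fixed edges. By
Proposition~\ref{invariant}, the coinvariants of $M(G_j)$ are
generated by $\eps_1,\eps_2$ subject to
\[ \eps_1=m\eps_1+(j+1)m\eps_2,\qquad \eps_2=2\eps_1+2\eps_2.\]
The second relation says that $\eps_2=-2\eps_1$, and the first then
becomes $\big((2j+1)m+1\big)\eps_1=0$. So the coinvariants are cyclic
of order $(2j+1)m+1$, and the isomorphism class of $G_j$ determines
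$j$.
\end{proof}

Extending scalars, we have $RG_j\cong RG_0$ for every commutative
ring $R$. Thus no choice of coefficients separates these groups. We
also see why the family cannot be larger. If $G$ is finitely
generated and $\Z G'\cong\Z G$, then $G'$ is finitely generated, as
in the proof of Lemma~\ref{transfer}. It embeds in the countable
group of units of $\Z G$, which has only countably many finitely
generated subgroups.

\section{The Locally Finite Version}

For a chain we may twist independently at infinitely many vertices.
Fix a sequence $\ell_0,\ell_1,\ldots$ of primes not dividing $m$, in
which every such prime occurs infinitely often. For any set $\Pi$ of
primes not dividing $m$, let $G_\Pi$ be the group of the chain with
\[ E_n=\begin{cases}\ell_nS&\hbox{if }\ell_n\in\Pi,\\
S+(\ell_n-1)T&\hbox{if }\ell_n\notin\Pi.\end{cases}\]

\begin{thm}\label{locfin}
The $G_\Pi$ are continuum many pairwise non-isomorphic countably
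infinite locally finite simple groups. Their integral group rings are
all isomorphic, and so are their group $C^*$-algebras.
\end{thm}
\begin{proof}
The underlying graph does not depend on $\Pi$, and by
Corollary~\ref{ST} the two possible actions on $E_n$ are
$\Z$-equivalent. So Theorem~\ref{twist} and
Proposition~\ref{unitary} give the isomorphisms of algebras.

By Proposition~\ref{invariant}, the coinvariants of $M(G_\Pi)$ have
generators $\eps_n$ and relations $\eps_n=|E_n^H|\,\eps_{n+1}$, where
$|E_n^H|$ is $\ell_nm$ if $\ell_n\in\Pi$ and $m$ otherwise. This is
the additive group of the subring of $\Q$ generated by $1/m$ and the
$1/\ell$ with $\ell\in\Pi$. For a prime $\ell$ not dividing $m$, it
is $\ell$-divisible exactly when $\ell\in\Pi$. So the isomorphism
class of $G_\Pi$ determines $\Pi$.

In a chain, elementary maps preserve the length of paths. Hence
$G_\Pi$ is the increasing union of the finite groups
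$W_n=H\wr\Sym(P_n)$ of tables $P_n\to P_n$, where $P_n$ is the set of
paths of length $n$. As $H$ is abelian, the commutator subgroup
$W_n'$ consists of the tables whose permutation is even and whose
labels have product $1$. On passing from $W_n$ to $W_{n+1}$, each
label is repeated $|E_n|$ times, and $|E_n|$ is a multiple of $6$.
Moreover the new permutation is even, because $|E_n|$ is even and $H$
acts on $E_n$ by even permutations. Thus $W_n\subset W_{n+1}'$.

Let $N$ be a normal subgroup of $G_\Pi$ containing $g\ne1$. For all
large $n$ we have $g\in W_n$, the element $g$ permutes $P_n$
non-trivially, and $|P_n|\ge5$. The image of $N\cap W_n$ in
$\Sym(P_n)$ then contains $\Alt(P_n)$. Taking commutators with the
base group $H^{P_n}$, we find that $N$ contains all elements of the
base whose labels have product $1$. The quotient of $W_n$ by these
elements is $H\times\Sym(P_n)$. Taking commutators with $\Alt(P_n)$
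shows that the image of $N\cap W_n$ in this quotient contains
$1\times\Alt(P_n)$. So $N\supset W_n'\supset W_{n-1}$ for all large
$n$, and $N=G_\Pi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDJ} C. Bleak, C. Donoven and J. Jonu\v{s}as, Some
isomorphism results for Thompson-like groups $V_n(G)$,
\emph{Israel J. Math.} 222 (2017), 1--19.

\bibitem{Bro} K.S. Brown, \emph{Cohomology of Groups}, Graduate Texts
in Mathematics 87, Springer, 1982.

\bibitem{Cun} J. Cuntz, Automorphisms of certain simple
$C^*$-algebras, in \emph{Quantum Fields -- Algebras, Processes},
Springer, 1980, 187--196.

\bibitem{CR} C.W. Curtis and I. Reiner, \emph{Methods of
Representation Theory}, Vol.~II, Wiley, 1987.

\bibitem{Dri} V.G. Drinfeld, Quasi-Hopf algebras, \emph{Leningrad
Math. J.} 1 (1990), 1419--1457.

\bibitem{DM} A. Dudko and K. Medynets, Finite factor representations
of Higman--Thompson groups, \emph{Groups Geom. Dyn.} 8 (2014),
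375--389.

\bibitem{FH} D.S. Farley and B. Hughes, Finiteness properties of some
groups of local similarities, \emph{Proc. Edinb. Math. Soc.} 58
(2015), 379--402; arXiv:1206.2692.

\bibitem{Fra} J. Franks, Flow equivalence of subshifts of finite
type, \emph{Ergodic Theory Dynam. Systems} 4 (1984), 53--66.

\bibitem{Her} M. Hertweck, A counterexample to the isomorphism
problem for integral group rings, \emph{Ann. of Math.} 154 (2001),
115--138.

\bibitem{Hig40} G. Higman, \emph{Units in Group Rings}, D.Phil.
thesis, University of Oxford, 1940.

\bibitem{Hig74} G. Higman, \emph{Finitely Presented Infinite Simple
Groups}, Notes on Pure Mathematics 8, Australian National University,
1974.

\bibitem{Jac} H. Jacobinski, Genera and decompositions of lattices
over orders, \emph{Acta Math.} 121 (1968), 1--29.

\bibitem{Jon} V.F.R. Jones, Some unitary representations of
Thompson's groups $F$ and $T$, \emph{J. Comb. Algebra} 1 (2017),
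1--44.

\bibitem{KLST} W. Kimmerle, R. Lyons, R. Sandling and D.N. Teague,
Composition factors from the group ring and Artin's theorem on orders
of simple groups, \emph{Proc. London Math. Soc.} 60 (1990), 89--122.

\bibitem{MdR} L. Margolis and \'A. del R\'{\i}o, Finite subgroups of
group rings: a survey, arXiv:1809.00718.

\bibitem{Mat} H. Matui, Topological full groups of one-sided shifts
of finite type, \emph{J. Reine Angew. Math.} 705 (2015), 35--84.

\bibitem{Maz} M. Mazur, On the isomorphism problem for integral group
rings of infinite groups, \emph{Exposition. Math.} 13 (1995),
433--445.

\bibitem{Nek} V. Nekrashevych, Cuntz--Pimsner algebras of group
actions, \emph{J. Operator Theory} 52 (2004), 223--249.

\bibitem{RS} K.W. Roggenkamp and L.L. Scott, Isomorphisms of $p$-adic
group rings, \emph{Ann. of Math.} 126 (1987), 593--647.

\bibitem{RZ} K.W. Roggenkamp and A. Zimmermann, A counterexample for
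the isomorphism-problem of polycyclic groups, \emph{J. Pure Appl.
Algebra} 103 (1995), 101--103.

\bibitem{Rub} M. Rubin, Locally moving groups and reconstruction
problems, in \emph{Ordered Groups and Infinite Permutation Groups},
Kluwer, 1996, 121--157.

\bibitem{Sco} L.L. Scott, Integral equivalence of permutation
representations, in \emph{Group Theory (Granville, OH, 1992)}, World
Scientific, 1993, 262--274.

\bibitem{Ser} J.-P. Serre, \emph{Linear Representations of Finite
Groups}, Graduate Texts in Mathematics 42, Springer, 1977.

\bibitem{TV} H.P. Tong-Viet, Simple classical groups of Lie type are
determined by their character degrees, \emph{J. Algebra} 357 (2012),
61--68.

\end{thebibliography}

\end{document}
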